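\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Div}{\operatorname{div}}
\allowdisplaybreaks

\title{On locally symmetric almost K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.2cm}
\begin{abstract}
We settle the integrability problem for almost K\"ahler structures on compact locally symmetric spaces of arbitrary dimension:

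\medskip
If $(M,g)$ is a compact Riemannian manifold with parallel curvature tensor, then every symplectic form compatible with $g$ is parallel. Compactness can be weakened to completeness and finite volume, although not to completeness alone. It follows that the Goldberg conjecture holds for all locally homogeneous Einstein metrics, whatever the sign of the scalar curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

An almost K\"ahler structure on a Riemannian manifold $(M^{2n},g)$ is an orthogonal almost complex structure $J$ whose fundamental form $\omega=g(J\cdot,\cdot)$ is closed. It is called \emph{strict} if it is not K\"ahler. Write $\nabla$ for the Levi-Civita connection and $R$ for its curvature. This article concerns the following question:

\begin{quote}
Suppose that $M$ is compact, $d\omega=0$ and $\nabla R=0$. Does it follow that $\nabla\omega=0$?
\end{quote}

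\noindent The structure $J$ is not assumed to be invariant under any of the local isometries of $g$. Replacing $\nabla R=0$ by $\Ric=\lambda g$ gives the Goldberg conjecture \cite{Gol}, which Sekigawa proved for $\lambda\geq0$ \cite{Sek}. His theorem has recently been extended to complete gradient shrinking Ricci solitons by Xie \cite{Xie}, and Fowdar has found its analogue for $\mathrm{Sp}(2)\mathrm{Sp}(1)$-structures \cite{Fow}. The case $\lambda<0$ is open, and compact quotients of irreducible symmetric spaces of non-compact type are the classical Einstein manifolds on which to test it. We go through what is known about the question, and refer to \cite{AD} for a survey.

For symmetric spaces of compact type the answer is positive, and the obstruction to a strict structure is local, see \cite{Her} and \cite[Remark 2]{ADM}. Real hyperbolic spaces also carry no local strict structure, by work of Olszak, Oguro, Sekigawa and Armstrong, see \cite{Ols,Og97,Arm}.

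For other symmetric spaces of non-positive curvature no local argument can succeed. Oguro and Sekigawa found strict structures on $\R H^3\times\R$ \cite{OS}. Apostolov, Dr\u{a}ghici and Moroianu found them on irreducible Hermitian symmetric spaces, for instance on $\mathrm{SO}(2,n)/\mathrm{SO}(2)\times\mathrm{SO}(n)$ for every $n\geq3$ \cite{ADM}. The latter examples are complete and Einstein.

Under the compactness hypothesis, Murakoshi, Oguro and Sekigawa gave a positive answer in dimension four \cite{MOS}. In higher dimensions Oguro did so under the extra assumption that $M$ is weakly $*$-Einstein with non-negative $*$-scalar curvature \cite{Og98}. To our knowledge the general case has remained open since then. We show that no extra assumption is needed:

\begin{theorem}\label{thm:main}
Every almost K\"ahler structure on a compact locally symmetric space is K\"ahler. More generally, this holds on every complete locally symmetric space of finite volume.
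\end{theorem}

The universal cover may have any number of compact, flat and non-compact factors, so $g$ need not be Einstein. The examples above show that the volume hypothesis cannot be dropped. Theorem \ref{thm:main} does not settle the Goldberg conjecture in general. It does settle it for locally homogeneous metrics, because B\"ohm and Lafuente proved that a compact locally homogeneous Einstein manifold with negative scalar curvature is locally symmetric \cite[Corollary D]{BL}.

\begin{corollary}\label{cor:goldberg}
A compact almost K\"ahler Einstein manifold whose metric is locally homogeneous is K\"ahler.
\end{corollary}

There is a similar consequence for the odd-dimensional Goldberg problem studied in \cite{CF}. An almost contact metric structure, with $1$-form $\sigma$ and fundamental $2$-form $\Phi$, is \emph{almost coK\"ahler} if both forms are closed and \emph{coK\"ahler} if both are parallel.

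\begin{corollary}\label{cor:odd}
A compact almost coK\"ahler manifold is coK\"ahler if its metric is locally symmetric, or if its metric is locally homogeneous and Einstein.
\end{corollary}

\noindent\textbf{Strategy of proof.} We start from the method of \cite{Fow}, which builds on \cite{Sek,CI}. One varies the Yang--Mills functional in the direction of the intrinsic torsion, does the same for the pairing of the Pontryagin form with a closed form, and combines the results so as to cancel the curvature that the torsion does not control. For $\mathrm{U}(n)$-structures this gives Sekigawa's formula
\[
\int_M\big(|W|^2+\mathcal H\big)\vol=0,
\]
where $W$ is the $(4,0)$-part of $R$. The remainder $\mathcal H$ is non-negative when $\Ric\geq0$, which takes care of the compact factors. On the other factors it has no evident sign. However, $\mathcal H$ is a divergence when $\nabla R=0$, so we still obtain $W=0$. The only other global information we need is that the images of $\omega$ under parallel endomorphisms, in particular the $*$-Ricci form $R(\omega)$, are closed and co-closed.

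The main new step is local. The condition $W=0$ determines the derivative of the torsion along the image of the Nijenhuis tensor. A Bochner formula taken in these directions only is therefore purely algebraic, and it turns out to be a perfect square. Its vanishing is a moment map equation in the Lie algebra of the symmetric space, and this equation forces the torsion to be zero.

Section \ref{sec:background} fixes conventions and recalls the standard formulae. Section \ref{sec:integral} contains the global part of the argument, and Section \ref{sec:pointwise} the local part, followed by the proofs of the statements above.

\medskip
\noindent\textbf{AI disclosure.} This article was written by an AI system. None of the proofs relies on a computer calculation.

\section{Background on almost K\"ahler and symmetric spaces}\label{sec:background}

Let $(M^{2n},g,J,\omega)$ be a connected almost K\"ahler manifold. We extend all tensors complex multilinearly and write $V=T^{1,0}M$. Components refer to a local frame $e_1,\dots,e_n$ of $V$ with $g(e_i,\bar e_j)=\delta_{ij}$. An index $i$ stands for $e_i$ and $\bar i$ for $\bar e_i$, and a letter occurring twice in a product, barred or not, is summed from $1$ to $n$. An expression such as $\nabla_{\bar i}R_{ijkl}$ denotes components of the tensor $\nabla R$. The Hermitian product $\langle\cdot,\cdot\rangle$ is linear in its first argument, and the squared norm of a tensor is the sum of the squared moduli of its components. Our curvature conventions are
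\[
R(u,v)=[\nabla_u,\nabla_v]-\nabla_{[u,v]},\qquad R(u,v,w,z)=g(R(u,v)w,z),\qquad \Ric(u,v)=\tr\big(w\mapsto R(w,u)v\big).
\]
An endomorphism $A$ acts on tensors as a derivation, so $(A\cdot\phi)(u_1,\dots,u_r)=-\sum_s\phi(u_1,\dots,Au_s,\dots,u_r)$ for a covariant tensor $\phi$. We write $A'=\frac12(A-JAJ)$ for the part of $A$ that commutes with $J$.

The intrinsic torsion is $T_u=\frac12J\nabla_uJ$. It is skew-symmetric and anticommutes with $J$, and the canonical connection $D=\nabla-T$ preserves $g$ and $J$. Put $T(u,v,w)=g(T_uv,w)$. Then $(\nabla_u\omega)(v,w)=2T(u,Jv,w)$, so $d\omega=0$ says that $T_{\bar ijk}=0$ and that the cyclic sum of $T_{ijk}$ vanishes. Thus
\begin{equation}\label{eq:T}
T_{e_i}e_j=T_{ijk}\bar e_k,\qquad T_{e_i}\bar e_j=0,\qquad T_{ijk}=-T_{ikj},\qquad T_{ijk}+T_{jki}+T_{kij}=0.
\end{equation}
We denote by $\tau$ the $(3,0)$-tensor with components $T_{ijk}$, and by $\bar T_{ijk}$ their complex conjugates. The structure is K\"ahler exactly when $\tau=0$. Since $T_{e_i}\bar e_i=0$, the Riemannian divergences of a $(1,0)$-form $\alpha$ and a $(0,1)$-form $\beta$ are
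\[
\Div\alpha=D_{\bar i}\alpha_i,\qquad \Div\beta=D_i\beta_{\bar i}.
\]

The torsion of $D$ is $\Theta(u,v)=T_vu-T_uv$. By \eqref{eq:T} we have $\Theta(e_i,\bar e_j)=0$ and $\Theta(\bar e_i,\bar e_j)=\bar T_{pij}e_p$. The curvatures of the two connections are related by
\begin{equation}\label{eq:RRD}
R(u,v)=\underbrace{R^D(u,v)+[T_u,T_v]}_{R(u,v)'}+(D_uT)_v-(D_vT)_u+T_{\Theta(u,v)}.
\end{equation}
The part of \eqref{eq:RRD} that anticommutes with $J$ gives the following formulae, the last of which is Gray's identity \cite{Gray}:
\begin{align}
R_{ijkl}&=D_iT_{jkl}-D_jT_{ikl},\label{eq:R40}\\
R_{\bar ijkl}&=D_{\bar i}T_{jkl},\label{eq:R31}\\
R_{\bar i\bar jkl}&=\bar T_{pij}T_{pkl}.\label{eq:Gray}
\end{align}
In particular $|\tau|^2=R_{\bar i\bar jij}$. The components $R_{i\bar jk\bar l}$, which survive in the K\"ahler case, are not controlled by the torsion.

Let $W$ be the $(4,0)$-tensor with components $R_{ijkl}$, and set
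\[
\rho(u,v)=R(u,v,e_p,\bar e_p),\qquad Y_{j\bar k}=T_{jpq}\bar T_{kpq},\qquad Z_{j\bar k}=T_{pqj}\bar T_{pqk}.
\]
The $2$-form $\rho$ is a constant imaginary multiple of the $*$-Ricci form $R(\omega)$. The matrices $Y$ and $Z$ are Hermitian and non-negative, and both have trace $|\tau|^2$. We need two contractions of the first Bianchi identity:
\begin{equation}\label{eq:contractions}
R_{\bar i\bar ji\bar l}-R_{\bar i\bar li\bar j}=\rho_{\bar l\bar j},\qquad\qquad \rho_{j\bar k}=\Ric_{j\bar k}+2Z_{j\bar k}.
\end{equation}
The first is the cyclic identity in the three barred indices. For the second, write
\[
\Ric_{j\bar k}=R_{pj\bar k\bar p}+R_{\bar pj\bar kp}=R_{\bar k\bar ppj}+\rho_{j\bar k}-R_{\bar k\bar pjp}
\]
and apply \eqref{eq:Gray}.

Suppose now that $\nabla R=0$. For the facts recalled in this paragraph see \cite{Hel}. The holonomy algebra $\mathfrak h$ at a point is spanned by the endomorphisms $R(u,v)$, and
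\begin{equation}\label{eq:sym}
D_uR=-T_u\cdot R,\qquad\qquad A\cdot R=0\quad\text{for all }A\in\mathfrak h_\C.
\end{equation}
The second equation can also be written $[A,R(u,v)]=R(Au,v)+R(u,Av)$. If $M$ is complete, its universal cover is a Riemannian product $M_+\times S$ of simply connected symmetric spaces, where $M_+$ is compact with $\Ric>0$ and $S$ has non-positive curvature. The flat factor is included in $S$. Regard $R$ as a symmetric bilinear form on bivectors by $R(u\wedge v,w\wedge z)=R(u,v,w,z)$, and put $R(u\wedge v)=R(u,v)$. The curvature operator of $S$ is non-positive, which in our convention means that $R(\xi,\bar\xi)\geq0$ for every complex bivector $\xi$. By the Cauchy--Schwarz inequality, on $S$ we have
\begin{equation}\label{eq:semidef}
R(\xi,\bar\xi)=0\quad\Longrightarrow\quad R(\xi)=0.
\end{equation}

The volume hypothesis is used only through the following standard lemma. Its second part rests on Chern's observation that parallel endomorphisms commute with the Hodge Laplacian \cite{Chern}.

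\begin{lemma}\label{lem:volume}
Let $M$ be a complete almost K\"ahler manifold of finite volume.
\begin{enumerate}
\item[(i)] If a $1$-form and its divergence are bounded, then the divergence has integral zero.
\item[(ii)] If $P$ is a $\nabla$-parallel endomorphism of $\Lambda^2T^*M$, then $P\omega$ is closed and co-closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose compactly supported functions $0\leq\chi_r\leq1$ with $\chi_r=1$ on the ball of radius $r$ about a fixed point and $|d\chi_r|\leq 2/r$. Integrating by parts against $\chi_r$ and letting $r\to\infty$ gives (i).

The form $\omega$ is closed, and it is co-closed because $*\omega=\omega^{n-1}/(n-1)!$. In the Weitzenb\"ock formula, $\Delta-\nabla^*\nabla$ is a sum of compositions of elements of the holonomy algebra, so $\Delta$ commutes with $P$. Hence $\psi=P\omega$ is a bounded form with $\Delta\psi=0$. Pairing this equation with $\chi_r^2\psi$ gives
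\[
\int_M\chi_r^2\big(|d\psi|^2+|\delta\psi|^2\big)\vol\leq C\int_M|d\chi_r|^2|\psi|^2\,\vol,
\]
and the right-hand side tends to zero.
\end{proof}

\section{The integral identities}\label{sec:integral}

Following \cite[\S3]{Fow}, we join the canonical connection to the Levi-Civita connection by the family $D+tT$, with curvature $F_t$. The two variations at $t=1$ are expressed through the three functions
\[
Q_1=\bar T_{jkl}\nabla_{\bar i}R_{ijkl},\qquad Q_2=\bar T_{jkl}\nabla_iR_{\bar ijkl},\qquad Q_3=\bar T_{jkl}\nabla_jR_{i\bar ikl}.
\]
As $M$ may be non-compact, we derive each identity in pointwise form and integrate only at the end.

\subsection{The Yang--Mills identity}

On a compact manifold, the derivative of $\int_M|F_t|^2\vol$ at $t=1$ is a constant multiple of the real part of $\int_M(Q_1+Q_2)\vol$. If the Ricci tensor is parallel, the contracted second Bianchi identity gives the Yang--Mills equation $\nabla_{\bar i}R_{ijkl}+\nabla_iR_{\bar ijkl}=0$, and so
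\begin{equation}\label{eq:YM}
Q_1+Q_2=0.
\end{equation}
To compute $Q_1$, let $\alpha_i=R_{ijkl}\bar T_{jkl}$. Since $T_{\bar e_i}$ annihilates $V$, we have $\nabla_{\bar i}R_{ijkl}=D_{\bar i}R_{ijkl}$. Using the skew-symmetry of $R_{ijkl}$ in $i,j$ and \eqref{eq:R40}, we find
\begin{equation}\label{eq:Q1}
\Div\alpha=Q_1+R_{ijkl}\overline{D_iT_{jkl}}=Q_1+\tfrac12|W|^2.
\end{equation}
The same computation for $Q_2$ produces the term $\bar T_{jkl}T_{ilp}R_{\bar ijk\bar p}$, which involves the uncontrolled part of the curvature. We therefore eliminate $Q_2$.

\subsection{The Chern--Weil identity}

Since $\omega$ is closed, on a compact manifold $\int_M\tr(F_t\wedge F_t)\wedge\omega^{n-2}$ does not depend on $t$. Its derivative at $t=1$ is $2\int_M\tr(T\wedge d^\nabla R)\wedge\omega^{n-2}$, and the component of $d^\nabla R=0$ that it involves is
\[
\nabla_{\bar i}R_{ijkl}+\nabla_iR_{j\bar ikl}+\nabla_jR_{\bar iikl}=0.
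\]
Contracting with $\bar T_{jkl}$ gives
\begin{equation}\label{eq:CW}
Q_1-Q_2-Q_3=0.
\end{equation}
To compute $Q_3$, let $\beta_{\bar j}=\rho_{kl}\bar T_{jkl}$. The trace defining $\rho$ commutes with $D$, so \eqref{eq:T} gives
\[
D_j\rho_{kl}=D_jR_{i\bar ikl}=\nabla_jR_{i\bar ikl}+T_{jip}R_{\bar p\bar ikl}+T_{jkp}\rho_{\bar pl}+T_{jlp}\rho_{k\bar p}.
\]
By \eqref{eq:Gray} the second term on the right is $-Y_{j\bar q}T_{qkl}$, and by \eqref{eq:R31} we have $D_j\bar T_{jkl}=-\overline{\rho_{kl}}$. Therefore
\begin{equation}\label{eq:Q3}
\Div\beta=Q_3-\mathcal H,\qquad\text{where}\qquad \mathcal H:=\rho_{kl}\overline{\rho_{kl}}+|Y|^2+2\rho_{l\bar p}Z_{p\bar l}.
\end{equation}

\subsection{Combining the two identities}

The sum of \eqref{eq:YM} and \eqref{eq:CW} is $2Q_1=Q_3$. By \eqref{eq:Q1} and \eqref{eq:Q3}, an almost K\"ahler manifold with parallel Ricci tensor therefore satisfies
\begin{equation}\label{eq:Sekigawa}
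\Div(2\alpha-\beta)=|W|^2+\mathcal H.
\end{equation}
This is a version of Sekigawa's formula, and part (i) of the next proposition is the known argument of \cite{Sek}, see also \cite[\S2]{ADM}.

\begin{proposition}\label{prop:global}
\leavevmode
\begin{enumerate}
\item[(i)] A compact almost K\"ahler manifold with parallel, non-negative Ricci tensor is K\"ahler.
\item[(ii)] On a complete locally symmetric almost K\"ahler manifold of finite volume,
\begin{equation}\label{eq:conditions}
W=0,\qquad d\rho=0,\qquad \delta\rho=0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq:contractions} we have $\rho_{l\bar p}Z_{p\bar l}=\Ric_{l\bar p}Z_{p\bar l}+2|Z|^2\geq0$, so $\mathcal H\geq|Y|^2$. Integrating \eqref{eq:Sekigawa} gives $Y=0$ and hence $\tau=0$.

(ii) The norm of $R$ is constant, so $\tau$ is bounded by \eqref{eq:Gray}. Hence $\alpha$, $\beta$, $W$ and $\mathcal H$ are bounded. As $Q_3=0$, equation \eqref{eq:Q3} shows that the remainder $\mathcal H$ is the divergence of $-\beta$. Then \eqref{eq:Sekigawa} reduces to $2\Div\alpha=|W|^2$, as can also be read off from \eqref{eq:Q1}. Lemma \ref{lem:volume}(i) gives $W=0$. The other two equations follow from Lemma \ref{lem:volume}(ii) with $P$ the curvature operator.
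\end{proof}

\subsection{Removing the compact factor}

The local argument will need \eqref{eq:semidef}, so we first separate the two signs of the curvature.

\begin{proposition}\label{prop:split}
Let $M$ be a complete locally symmetric almost K\"ahler manifold of finite volume. The lifted structure on $M_+\times S$ is the product of a K\"ahler structure on $M_+$ and an almost K\"ahler structure on $S$ which satisfies \eqref{eq:conditions}.
\end{proposition}

\begin{proof}
The distribution $TM_+$ is the sum of the eigenspaces of $\Ric$ with positive eigenvalue, so it descends to a parallel distribution on $M$. Write $\omega=\omega_++\mu+\omega_S$ according to the decomposition
\[
\Lambda^2=\Lambda^2T^*M_+\oplus(T^*M_+\otimes T^*S)\oplus\Lambda^2T^*S.
\]
By Lemma \ref{lem:volume}(ii), each of the three summands is closed and co-closed. On the product we have $d=d_++d_S$ and $\delta=\delta_++\delta_S$. Comparing bidegrees, each summand is annihilated by all four of these operators.

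For $s\in S$ and $v\in T_sS$, the $1$-form $\mu(\cdot,v)$ is thus closed and co-closed on the compact simply connected manifold $M_+\times\{s\}$. Hence $\mu=0$, and $J$ preserves both factors. The equations $d_S\omega_+=0$ and $d_+\omega_S=0$ say that $\omega_+$ and $\omega_S$ are pulled back from $M_+$ and $S$. So the structure is a product of two almost K\"ahler structures. The first is K\"ahler by Proposition \ref{prop:global}(i). The tensors $W$ and $\rho$ of a product are the sums of those of its factors, so the second satisfies \eqref{eq:conditions} by Proposition \ref{prop:global}(ii).
\end{proof}

\section{The pointwise argument}\label{sec:pointwise}

It remains to prove the following statement, in which completeness is not assumed.

\begin{theorem}\label{thm:local}
Let $(S,g,J)$ be an almost K\"ahler manifold which is locally isometric to a symmetric space of non-positive curvature. If \eqref{eq:conditions} holds, then $(S,g,J)$ is K\"ahler.
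\end{theorem}

We assume these hypotheses until the theorem is proved. Capital letters $I,K,L$ denote ordered pairs of indices, and sums over them are always written out. For $I=(i,j)$ set
\[
X_I=\bar T_{pij}e_p\in V,\qquad B_I=R(\bar e_i,\bar e_j)\in\mathfrak h_\C,\qquad \gamma_I=B_I'.
\]
Thus $\gamma_I$ is skew-symmetric for $g$, and $\gamma_Ie_k=R_{\bar i\bar jk\bar l}e_l$. By \eqref{eq:Gray}, the $\bar V$-component of $B_Ie_k$ is $\bar T_{pij}T_{pkl}\bar e_l=T_{X_I}e_k$. The $V$-component of $B_I\bar e_k$ vanishes because $W=0$. Hence
\begin{equation}\label{eq:B}
B_I=\gamma_I+T_{X_I}.
\end{equation}
Our aim is to show that the element
\begin{equation}\label{eq:eta}
\eta:=\sum_I\Big(R(X_I,\bar X_I)-[B_I,\bar B_I]\Big)\in\mathfrak h_\C
\end{equation}
vanishes, and to deduce from this that $\tau=0$.

\subsection{A Bochner formula in each direction}

Put $\Gamma_{mk\bar l}=T_{mpq}R_{\bar p\bar qk\bar l}$. The form $\rho$ is the contraction of the $\nabla$-parallel tensor $R$ with the $D$-parallel tensor $e_p\otimes\bar e_p$. By \eqref{eq:T} and $W=0$, this gives
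\[
\nabla_m\rho_{k\bar l}=T_{mpq}R_{k\bar l\bar q\bar p}=-\Gamma_{mk\bar l},\qquad\qquad \nabla_{\bar m}\rho_{kl}=\bar T_{mpq}R_{klpq}=0.
\]
Consequently $d\rho(e_m,e_k,\bar e_l)=\Gamma_{km\bar l}-\Gamma_{mk\bar l}$ and $\delta\rho(e_k)=-\Gamma_{mk\bar m}$. So \eqref{eq:conditions} implies that both traces of $\Gamma$ vanish:
\begin{equation}\label{eq:traces}
\Gamma_{mk\bar m}=0,\qquad\qquad T_{kpq}\rho_{\bar p\bar q}=\Gamma_{km\bar m}=0.
\end{equation}

Consider the complex $1$-form $\theta(u)=\langle D_u\tau,\tau\rangle$. By the conjugate of \eqref{eq:R31},
\[
\overline{\theta(\bar e_k)}=T_{mpq}D_k\bar T_{mpq}=T_{mpq}R_{k\bar m\bar p\bar q}=\Gamma_{mk\bar m}=0.
\]
Next we differentiate $|\tau|^2=R_{\bar i\bar jij}$, using \eqref{eq:sym}, \eqref{eq:contractions} and \eqref{eq:traces} in turn:
\[
\theta(e_k)+\overline{\theta(\bar e_k)}=D_kR_{\bar i\bar jij}=2T_{kjl}R_{\bar i\bar ji\bar l}=T_{kjl}\rho_{\bar l\bar j}=0.
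\]
Thus $\theta$ vanishes identically. Expanding $d\theta(u,\bar u)=0$, we obtain
\begin{equation}\label{eq:Bochner}
\big\langle R^D(u,\bar u)\cdot\tau,\tau\big\rangle=|D_u\tau|^2-|D_{\bar u}\tau|^2\qquad\text{for every }u\in V.
\end{equation}

\subsection{The derivative terms}

For general $u$ we have no expression for $D_u\tau$. For the vectors $X_I$, however, the right-hand side of \eqref{eq:Bochner} can be computed after summation.

\begin{lemma}\label{lem:derivatives}
We have $D_{X_I}\tau=\gamma_I\cdot\tau$ for every $I$, and
\begin{equation}\label{eq:swap}
\sum_I|D_{\bar X_I}\tau|^2=\sum_I|\bar\gamma_I\cdot\tau|^2.
\end{equation}
\end{lemma}

\begin{proof}
Apply $D_m$ to \eqref{eq:Gray}. We use \eqref{eq:sym} on the left-hand side, and $D_m\bar T_{pij}=R_{\bar i\bar jm\bar p}$ on the right-hand side:
\[
T_{mkq}R_{\bar i\bar j\bar ql}+T_{mlq}R_{\bar i\bar jk\bar q}=R_{\bar i\bar jm\bar p}T_{pkl}+\bar T_{pij}D_mT_{pkl}.
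\]
Since $W=0$, equation \eqref{eq:R40} gives $D_mT_{pkl}=D_pT_{mkl}$. Therefore
\[
\bar T_{pij}D_pT_{mkl}=-R_{\bar i\bar jm\bar q}T_{qkl}-R_{\bar i\bar jk\bar q}T_{mql}-R_{\bar i\bar jl\bar q}T_{mkq},
\]
which is the first assertion.

For the second, we work at a fixed point $x$. Let $E\subset V_x$ be the span of the vectors $X_K$, and let $\pi:V_x\to E$ be the Hermitian orthogonal projection. We regard the $X_K$ as the components of a $V$-valued $(0,2)$-form $X$, namely $\bar\tau$ with its first index raised. The formula $D_m\bar T_{pkl}=R_{\bar k\bar lm\bar p}$ says that $(D_uX)_K=\gamma_Ku$ for $u\in V$. In particular,
\begin{equation}\label{eq:DX}
(D_{X_I}X)_K=\gamma_KX_I.
\end{equation}

Fix $I$, and let $\mathcal L$ send a tensor field $\phi$ to the tensor $D_{X_I}\phi-\gamma_I\cdot\phi$ at $x$. This operator satisfies the Leibniz rule, commutes with contractions, and annihilates $g$ and $J$. It therefore commutes with the decomposition into types. We have just shown that $\mathcal L\tau=0$, or equivalently $\mathcal L\bar X=0$. By \eqref{eq:sym} and \eqref{eq:B} we also have
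\[
\mathcal LR=-(T_{X_I}+\gamma_I)\cdot R=-B_I\cdot R=0.
\]
Now \eqref{eq:Gray} identifies one type component of $R$ with the tensor $g(X_K,\bar X_L)$. Applying $\mathcal L$ gives $g((\mathcal LX)_K,\bar X_L)=0$ for all $K$ and $L$, that is, $\pi(\mathcal LX)_K=0$. By \eqref{eq:DX} this reads
\[
\pi(\gamma_I\cdot X)_K=\pi\gamma_KX_I.
\]
On the other hand, for $K=(k,l)$ we have $(\gamma_I\cdot X)_K=\gamma_IX_K-X(\gamma_I\bar e_k,\bar e_l)-X(\bar e_k,\gamma_I\bar e_l)$, and the last two terms lie in $E$. Hence
\[
(1-\pi)(\gamma_I\cdot X)_K=(1-\pi)\gamma_IX_K.
\]
We take squared norms, sum over $I$ and $K$, and exchange the names $I$ and $K$ in the second sum:
\[
\sum_I|\gamma_I\cdot X|^2=\sum_{I,K}|\pi\gamma_KX_I|^2+\sum_{I,K}|(1-\pi)\gamma_IX_K|^2=\sum_{I,K}|\gamma_KX_I|^2=\sum_I|D_{X_I}X|^2.
\]
Lowering the index and taking complex conjugates gives \eqref{eq:swap}.
\end{proof}

\subsection{The algebraic relation}

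Since $\gamma_I$ is skew-symmetric for the complex bilinear form $g$, the Hermitian adjoint of its action on tensors is the action of $-\bar\gamma_I$. Hence $|\gamma_I\cdot\tau|^2-|\bar\gamma_I\cdot\tau|^2=\langle[\gamma_I,\bar\gamma_I]\cdot\tau,\tau\rangle$. Taking $u=X_I$ in \eqref{eq:Bochner}, summing over $I$ and using Lemma \ref{lem:derivatives}, we get
\[
\sum_I\Big\langle\big(R^D(X_I,\bar X_I)-[\gamma_I,\bar\gamma_I]\big)\cdot\tau,\tau\Big\rangle=0.
\]
By \eqref{eq:RRD} and \eqref{eq:B},
\[
R(X_I,\bar X_I)'=R^D(X_I,\bar X_I)+[T_{X_I},T_{\bar X_I}],\qquad [B_I,\bar B_I]'=[\gamma_I,\bar\gamma_I]+[T_{X_I},T_{\bar X_I}].
\]
The commutators of the torsion cancel in the difference, so $\langle\eta'\cdot\tau,\tau\rangle=0$. Writing out the action of $\eta'$ on the three arguments of $\tau$, this is
\begin{equation}\label{eq:pairing}
g(\eta e_k,\bar e_l)\big(Y_{l\bar k}+2Z_{l\bar k}\big)=0.
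\end{equation}

We claim that the left-hand side of \eqref{eq:pairing} is, up to sign, a square. More precisely, we claim that
\begin{equation}\label{eq:etazeta}
\eta=R(\zeta),\qquad\text{where}\qquad \zeta:=\big(Y_{l\bar k}+2Z_{l\bar k}\big)\,e_k\wedge\bar e_l.
\end{equation}
The first sum in \eqref{eq:eta} equals $Y_{l\bar k}R(e_k,\bar e_l)$ by the definition of $X_I$. For the second sum we use \eqref{eq:sym}, and then \eqref{eq:Gray} and \eqref{eq:contractions}:
\begin{align*}
\sum_I[B_I,\bar B_I]&=\big[R(\bar e_i,\bar e_j),R(e_i,e_j)\big]=2R\big(R(\bar e_i,\bar e_j)e_i,e_j\big)\\
&=2R_{\bar i\bar jil}\,R(\bar e_l,e_j)+2R_{\bar i\bar ji\bar l}\,R(e_l,e_j)\\
&=-2Z_{l\bar j}\,R(e_j,\bar e_l)+R(\xi),
\end{align*}
where $\xi=\rho_{\bar l\bar j}\,e_l\wedge e_j$. By \eqref{eq:Gray} and \eqref{eq:traces} we have $R(\xi,\bar\xi)=\sum_p|T_{plj}\rho_{\bar l\bar j}|^2=0$. Hence $R(\xi)=0$ by \eqref{eq:semidef}, which proves \eqref{eq:etazeta}.

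Equation \eqref{eq:pairing} now reads $R(\zeta,\zeta)=0$. As $Y$ and $Z$ are Hermitian, we have $\bar\zeta=-\zeta$. A second application of \eqref{eq:semidef} gives $\eta=R(\zeta)=0$, that is,
\begin{equation}\label{eq:key}
\sum_IR(X_I,\bar X_I)=\sum_I[B_I,\bar B_I].
\end{equation}

\subsection{Vanishing of the torsion}

Fix $x\in S$ and consider the Lie algebra $\mathfrak g=\mathfrak h\oplus T_xS$ of the symmetric space. It contains $\mathfrak h$ as a subalgebra, and its other brackets are $[A,u]=Au$ and $[u,v]=-R(u,v)$. We give $\mathfrak g$ the inner product for which the two summands are orthogonal, which equals $g$ on $T_xS$, and which is defined on $\mathfrak h$ by $(R(\xi_1),R(\xi_2))=R(\xi_1,\xi_2)$. This is well defined, and it is positive definite because $R$ is non-negative and satisfies \eqref{eq:semidef}.

We have $(A,R(u,v))=g(Au,v)$, so $\ad u$ is symmetric for $u\in T_xS$. Each $A\in\mathfrak h$ preserves $g$ and $R$, so $\ad A$ is skew-symmetric. For the induced Hermitian product on $\mathfrak g_\C$, this means that
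\[
(\ad u)^*=\ad\bar u\quad\text{for }u\in T_xS\otimes\C,\qquad\qquad (\ad A)^*=-\ad\bar A\quad\text{for }A\in\mathfrak h_\C.
\]
Let $N_1,\dots,N_r$ be the list of all the operators $\ad X_I$ and $\ad\bar B_I$. Then \eqref{eq:key} gives
\begin{equation}\label{eq:moment}
\sum_{s=1}^r[N_s,N_s^*]=\ad\sum_I\Big(-R(X_I,\bar X_I)+[B_I,\bar B_I]\Big)=0.
\end{equation}

Now let
\[
\mathfrak s=V_x\oplus[V_x,V_x]=V_x\oplus\operatorname{span}\{\bar B_I\}\subset\mathfrak g_\C.
\]
The condition $W=0$ says that each $\bar B_I=R(e_i,e_j)$ preserves $V_x$. By \eqref{eq:sym}, $\ad\bar B_I$ then preserves $[V_x,V_x]$ as well. So $\mathfrak s$ is a subalgebra, as is familiar from the twistor theory of symmetric spaces \cite{BR}, and every $N_s$ preserves it.

We finish with the usual trace argument for zeros of a moment map, compare \cite{King}. With respect to $\mathfrak g_\C=\mathfrak s\oplus\mathfrak s^\perp$, write
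\[
N_s=\begin{pmatrix}a_s&b_s\\0&c_s\end{pmatrix}.
\]
The upper left block of $[N_s,N_s^*]$ is $[a_s,a_s^*]+b_sb_s^*$, whose trace is $|b_s|^2$. By \eqref{eq:moment} every $b_s$ vanishes, so every $N_s^*$ preserves $\mathfrak s$. In particular $\ad B_I$ preserves $\mathfrak s$, and therefore
\[
R(\bar e_i,\bar e_j)V_x\subset\mathfrak s\cap(T_xS\otimes\C)=V_x.
\]
Since $V_x$ is isotropic, this means that $R_{\bar i\bar jkl}=0$. Hence $|\tau|^2=R_{\bar i\bar jij}=0$, and Theorem \ref{thm:local} is proved.

\begin{remark}
On real hyperbolic space $W=0$ and $\rho$ is a constant multiple of $\omega$, so Theorem \ref{thm:local} contains the local non-existence result recalled in the introduction. In general the condition $W=0$ alone is not enough. On $\R H^3\times\R$, the space studied in \cite{OS}, take
\[
g=\frac{dx^2+dy^2+dz^2}{z^2}+dt^2,\qquad \omega=d\Big(\frac{\cos t}{z}\Big)\wedge dx-d\Big(\frac{\sin t}{z}\Big)\wedge dy.
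\]
This is an almost K\"ahler structure, and $W=0$ because $g$ is conformally flat. It is strict, since $g$ has no non-zero parallel $2$-form.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:split}, the universal cover is the product of a K\"ahler manifold and an almost K\"ahler symmetric space of non-positive curvature satisfying \eqref{eq:conditions}. The second factor is K\"ahler by Theorem \ref{thm:local}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:goldberg} and \ref{cor:odd}]
Let $g$ be a locally homogeneous metric with $\Ric=\lambda g$ on a compact manifold. If $\lambda<0$, then $g$ is locally symmetric by \cite[Corollary D]{BL}. So Corollary \ref{cor:goldberg} follows from Theorem \ref{thm:main} when $\lambda<0$, and from Proposition \ref{prop:global}(i) when $\lambda\geq0$.

In the situation of Corollary \ref{cor:odd}, the form $\omega=\Phi+\sigma\wedge dt$ defines an almost K\"ahler structure on the Riemannian product $M\times S^1$. By the same dichotomy, this product is either locally symmetric or has parallel non-negative Ricci tensor. In both cases $\omega$ is parallel. Since $\partial_t$ is parallel, so are $\sigma$ and $\Phi$.
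\end{proof}

\end{document}
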